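\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\vp{\varphi}
\def\eps{\epsilon}
\def\ub{\mathbf{u}}
\def\vb{\mathbf{v}}
\def\wb{\mathbf{w}}
\def\nb{\mathbf{n}}
\def\fb{\mathbf{f}}
\def\gb{\mathbf{g}}
\def\rb{\mathbf{r}}
\def\BB{\mathbf{B}}
\def\BU{\mathbf{U}}
\def\BW{\mathbf{W}}
\def\BH{\mathbf{H}}
\def\BV{\mathbf{V}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\Hd{\mathcal{H}^{d-1}}
\def\R{\mathbb{R}}
\def\tchi{\tilde{\chi}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

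\title{Global weak solutions and weak-strong uniqueness for the Muskat problem with surface tension, and the sharp interface limit of the Cahn-Hilliard-Darcy system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two phase Muskat (Hele-Shaw) problem with surface tension, for arbitrary viscosities and densities, in 2D and 3D. Global finite energy weak solutions are constructed for every initial set of finite perimeter, with no hypothesis on the convergence of approximate energies at positive times. We prove that they coincide with the classical solution as long as it exists. Consequently, weak solutions of the Cahn-Hilliard-Darcy system with interface width $\eps$, mobility $m_0\eps\le m_\eps\to0$ and well-prepared data converge to the classical Muskat flow.
\end{abstract}

\section{Introduction}

The displacement of oil by water in a reservoir and viscous fingering in a Hele-Shaw cell lead to the same free boundary problem \cite{ST}. Two immiscible fluids obey Darcy's law, and the pressure jumps across their interface in proportion to its curvature. Since drops may pinch off or merge, one needs a notion of solution that survives topological changes. For the same reason, computations often rely on a diffuse-interface model. In both cases one would like to know that the classical flow is recovered while it is smooth. The purpose of this paper is to prove this.

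Let $\Omega\subset\R^d$ ($d=2,3$) be a bounded connected domain with smooth boundary and outer normal $\nb_\Omega$. One fluid occupies an open set $\Omega^+(t)\Subset\Omega$, which need not be connected. The other occupies $\Omega^-(t)=\Omega\setminus\overline{\Omega^+(t)}$. We write $\Gamma(t)=\partial\Omega^+(t)$ and let $z(\cdot,t)$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+(t)$.

\textbf{Governing PDE system}. Given viscosities $\nu_\pm>0$ and constant body forces $\fb_\pm\in\R^d$ (density times gravity), the velocities and pressures satisfy
\begin{equation}\label{M1}
\nu_\pm\ub^\pm=-\nabla p^\pm+\fb_\pm,\qquad \dv\ub^\pm=0,\qquad\text{in }\Omega^\pm(t).
\end{equation}

\textbf{Boundary and interface conditions}. With surface tension $\sigma>0$, we impose
\begin{align}
&\ub^-\cdot\nb_\Omega=0,&&\text{on }\partial\Omega,\label{M2}\\
&\ub^+\cdot\nabla z=\ub^-\cdot\nabla z=-\partial_tz,&&\text{on }\Gamma(t),\label{M3}\\
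&p^+-p^-=-\sigma\Delta z,&&\text{on }\Gamma(t).\label{M4}
\end{align}
No Rayleigh-Taylor sign condition is assumed.

\textbf{Diffuse-interface model}. The Cahn-Hilliard-Darcy system (CHD for short) reads
\begin{align}
&\partial_t\vp+\dv(\vp\ub)=m_\eps\Delta\mu,\label{C1}\\
&\mu=-\eps\Delta\vp+\eps^{-1}F'(\vp),\qquad F(s)=\tfrac14(1-s^2)^2,\label{C2}\\
&\nu(\vp)\ub=-\nabla p+\mu\nabla\vp+\fb(\vp),\qquad \dv\ub=0,\label{C3}
\end{align}
with $\ub\cdot\nb_\Omega=\nabla\vp\cdot\nb_\Omega=\nabla\mu\cdot\nb_\Omega=0$ on $\partial\Omega$. Here $\nu(\pm1)=\nu_\pm$ and $\fb(\pm1)=\fb_\pm$. We fix $\sigma=\int_{-1}^1\sqrt{2F}\,ds$. Any other value reduces to this one on multiplying $\nu_\pm,p^\pm,\fb_\pm$ by a constant.

The local theory of \eqref{M1}--\eqref{M4} is well developed; see \cite{PS,Ng} and the references there. For general data, Jacobs, Kim and M\'esz\'aros \cite{JKM} obtained global weak solutions by optimal transport, under the hypothesis that the approximate energies converge to the perimeter of the limit. The one-phase results \cite{CL,KL} are conditional in the same sense. The CHD system goes back to Lee, Lowengrub and Goodman \cite{LLG}, and formal asymptotics connect it with the Muskat problem \cite{LLG,DGL}. Fei \cite{Fei} obtained varifold limits by the method of Chen \cite{Chen}, without identifying them with classical solutions.

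Weak-strong uniqueness is known for several other interface problems. It was proved by Fischer and Hensel \cite{FH} for two phase Navier-Stokes flow, by Hensel and Laux \cite{HL} for varifold solutions of mean curvature flow, and by Fischer, Hensel, Laux and Simon \cite{FHLS} for the Mullins-Sekerka equation. The last equation is sometimes also called a Hele-Shaw problem, but there the potential is continuous and its flux jumps, the reverse of \eqref{M3}--\eqref{M4}.

We prove three results: global existence without a hypothesis of energy convergence (Theorem \ref{thmEx}), weak-strong uniqueness in the same class (Theorem \ref{thmuni}), and convergence of the CHD system to the classical Muskat flow (Corollary \ref{corlim}). As far as we know, none of them was available for the two phase problem. Like varifold solutions, our weak solutions may carry an energy defect once the classical solution has ceased to exist.

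To solve the CHD system we use the scheme of Han, Wang and Wu \cite{HWW}, who treated a Cahn-Hilliard-Stokes-Darcy system at fixed $\eps$. They discretize the transport term and the capillary force implicitly, so that the energy law is preserved, and solve each step by degree theory. They then obtain uniqueness by subtracting from the energy inequality the equations tested with the regular solution. Their comparison of $\nabla\vp$ with $\nabla\tilde\vp$ relies on fourth order diffusion and degenerates as $\eps\to0$. Our uniqueness proof has a similar form and rests on the comparison of normals used in \cite{FH}.

The main obstacle is specific to Darcy flow. The tangential velocity jumps across $\Gamma$, so the classical velocity is not an admissible test function. Moreover, the dissipation controls no derivative of the velocity. If $\cR$ denotes the relative energy, the layer between the two interfaces has volume of order $\cR^{1/2}$, and an error of this size does not give uniqueness. We therefore move the velocity jump onto a Lipschitz graph that follows the weak interface up to a set of area $O(\cR)$. The weak pressure may still have arbitrarily large jumps on the remaining pieces of interface. To control them, we show that a renormalized form of Darcy's law survives the limit $\eps\to0$, and then truncate the pressure.

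Several tools are borrowed. The form of the energy inequality and the passage to the limit at fixed times follow De Giorgi's approach to gradient flows, as used in \cite{SS,HL,HS}. The renormalized Darcy law is modelled on Ambrosio's chain rule criterion for $SBV$ functions \cite[Proposition 4.12]{AFP}. The truncation is that of De Giorgi, Carriero and Leaci \cite{DCL}. The Lipschitz approximation by slicing and maximal functions is a standard device from the regularity theory of minimal surfaces.

Section 2 contains the energy law, the weak formulation and the statements. Existence is proved in Section 3. Section 4 treats weak-strong uniqueness and the sharp interface limit.

\section{Preliminaries and Main Results}

\subsection{Functional spaces}

The norm of $L^2(\Omega)$ is written $\|\cdot\|$. Integrals without a domain are taken over $\Omega$, and $(\nabla\vb)_{ij}=\partial_jv_i$. We set
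\[
\BH=\Big\{\vb\in L^2(\Omega;\R^d):\ \int\vb\cdot\nabla\phi=0\ \ \forall\,\phi\in H^1(\Omega)\Big\},\qquad \BV=\BH\cap C^1(\overline\Omega;\R^d).
\]
For functions of bounded variation we refer to \cite{AFP}. If $\chi\in BV(\Omega;\{0,1\})$, then $D\chi=\nb\,\Hd|_S$, where $S$ is the reduced boundary of $\{\chi=1\}$ in $\Omega$ and $\nb$ is its inner normal. We put
\[
P(\chi)=\Hd(S),\qquad \nu_\chi=\nu_+\chi+\nu_-(1-\chi),\qquad \fb_\chi=\fb_+\chi+\fb_-(1-\chi).
\]
Let $\mathcal A$ be the class of $\Phi\in C^1(\R)$ whose derivative has compact support, and let $\osc\Phi=\sup\Phi-\inf\Phi$. We use the increasing function
\[
\ell(s)=s\log(e+1/s),\qquad \ell(0)=0.
\]

\subsection{Basic energy law}

A \emph{classical solution} on $[0,T]$ is a solution of \eqref{M1}--\eqref{M4} for which $\Gamma(t)$ is a smooth family of smooth closed hypersurfaces and $p^\pm$ are smooth up to the boundaries of their space-time domains. We then denote by $\tchi$ the indicator function of $\Omega^+(t)$ and put $\tilde\ub=\ub^\pm$ in $\Omega^\pm(t)$.

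\begin{lemma}[Basic energy law]\label{BEL}
A classical solution satisfies
\begin{equation}\label{law}
\sigma\frac{d}{dt}P(\tchi)+\int\nu_{\tchi}|\tilde\ub|^2=\int\fb_{\tchi}\cdot\tilde\ub,
\end{equation}
and $\int(\nu_{\tchi}\tilde\ub-\fb_{\tchi})\cdot\vb=\sigma\int_\Gamma\nb\otimes\nb:\nabla\vb$ for all $\vb\in\BV$.
\end{lemma}

\begin{proof}
Let $\vb\in\BV$ or $\vb=\tilde\ub$. Integration by parts in each phase gives
\[
\int(\nu_{\tchi}\tilde\ub-\fb_{\tchi})\cdot\vb=\int_\Gamma(p^+-p^-)\,\vb\cdot\nb=-\sigma\int_\Gamma\Delta z\,\vb\cdot\nb .
\]
The last integral is the first variation of area. It equals $\frac d{dt}P(\tchi)$ if $\vb=\tilde\ub$, and $\int_\Gamma(\dv\vb-\nb\otimes\nb:\nabla\vb)$ if $\vb\in\BV$.
\end{proof}

For the CHD system the energy is $E_\eps(\vp)=\int e_\eps$, where $e_\eps=\frac\eps2|\nabla\vp|^2+\eps^{-1}F(\vp)$. The counterpart of \eqref{law} is
\begin{equation}\label{EIeps}
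E_\eps(\vp(t))+\int_s^t\!\!\int\big(\nu(\vp)|\ub|^2+m_\eps|\nabla\mu|^2\big)\le E_\eps(\vp(s))+\int_s^t\!\!\int\fb(\vp)\cdot\ub .
\end{equation}
We shall use two parts of the Modica-Mortola theorem \cite{Mo}. First, a sequence with bounded $E_\eps(\vp_\eps)$ and $\eps\to0$ is precompact in $L^2(\Omega)$, and its limits have the form $2\chi-1$ with $\chi\in BV(\Omega;\{0,1\})$. Second, every $\chi_0\in BV(\Omega;\{0,1\})$ admits \emph{well-prepared data} $\vp_{0,\eps}\in H^1(\Omega)$, meaning that
\begin{equation}\label{wp}
\vp_{0,\eps}\to2\chi_0-1\ \text{ in }L^2(\Omega),\qquad E_\eps(\vp_{0,\eps})\to\sigma P(\chi_0).
\end{equation}

\subsection{Weak formulation and main results}

The coefficients of the CHD system are subject to the following conditions.
\begin{itemize}
\item[(A1)] $\nu:\R\to\R$ and $\fb:\R\to\R^d$ are continuous and bounded, $\inf\nu>0$, $\nu(\pm1)=\nu_\pm$ and $\fb(\pm1)=\fb_\pm$.
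\item[(A2)] $m_\eps\to0$ as $\eps\to0$, and $m_\eps\ge m_0\eps$ for some $m_0>0$.
\end{itemize}

\begin{definition}\label{defCHD}
A finite energy weak solution of the CHD system is a triple
\[
\vp\in C_w([0,T];H^1)\cap L^2(0,T;H^3),\qquad\mu\in L^2(0,T;H^1),\qquad\ub\in L^2(0,T;\BH)
\]
with the following properties. For all $\phi\in W^{1,4}(\Omega)$, $\frac d{dt}\int\vp\phi=\int(\vp\ub-m_\eps\nabla\mu)\cdot\nabla\phi$. For a.e.\ $t$, $\vp$ satisfies the Neumann condition and \eqref{C2}--\eqref{C3} hold with some $p\in H^1(\Omega)$. Inequality \eqref{EIeps} holds for a.e.\ $s$, including $s=0$, and all $t\in[s,T]$.
\end{definition}

For the sharp interface problem we first express Darcy's law at a fixed time. Let $\chi\in BV(\Omega;\{0,1\})$, $\wb\in\BH$ and $\gb=\nu_\chi\wb-\fb_\chi$, and let $\cD,Q\ge0$ and $K>0$ be numbers. We say that $\wb$ satisfies the \emph{force balance} if
\begin{equation}\label{FB}
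\Big|\int\gb\cdot\vb-\sigma\int_S\nb\otimes\nb:\nabla\vb\Big|\le K\ell(\cD)\|\nabla\vb\|_\infty,\qquad\forall\,\vb\in\BV .
\end{equation}
We say that $\wb$ satisfies the \emph{pressure law} if there is a measurable $p:\Omega\to\R$ such that, for all $\Phi\in\mathcal A$, $\phi\in C^1(\overline\Omega)$ and open $G\subset\Omega$, one has $\Phi(p-\phi)\in BV(\Omega)$ and
\begin{equation}\label{PL}
\begin{gathered}
\big|D\Phi(p-\phi)+\Phi'(p-\phi)(\gb+\nabla\phi)\big|(G)\le K\big(A_G\osc\Phi+\sqrt{A_GQ}\,\|\Phi'\|_\infty\big),\\
\text{where}\quad A_G=\sigma\Hd(S\cap G)+\cD .
\end{gathered}
\end{equation}
The numbers $\cD$ and $Q$ are defects of energy and of dissipation. When both vanish, \eqref{PL} expresses that $\gb=-\nabla p$ and that $p$ jumps only on $S$.

\begin{definition}\label{defweak}
Let $\chi_0\in BV(\Omega;\{0,1\})$. A pair
\[
\chi\in C([0,T];L^1(\Omega))\cap L^\infty(0,T;BV(\Omega;\{0,1\})),\qquad\ub\in L^2(0,T;\BH)
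\]
is a finite energy weak solution of the Muskat problem with initial datum $\chi_0$ if there are $K>0$ and nonnegative $\cD\in L^\infty(0,T)$, $\cS\in L^1(0,T)$ such that:

(1) For all $t$ and all $\phi\in C^1(\overline\Omega\times[0,T])$,
\begin{equation}\label{TR}
\int\chi(t)\phi(t)-\int\chi_0\phi(0)=\int_0^t\!\!\int\chi(\partial_t\phi+\ub\cdot\nabla\phi).
\end{equation}

(2) For a.e.\ $t$, $\ub(t)$ satisfies the force balance with $\chi(t)$ and $\cD(t)$.

(3) For a.e.\ $t$ there are $\wb\in\BH$ and $Q\ge0$ that satisfy the force balance and the pressure law with $\chi(t)$ and $\cD(t)$, and
\begin{equation}\label{slope}
\frac12\int\nu_{\chi(t)}|\wb|^2+Q\le\cS(t).
\end{equation}

(4) For a.e.\ $t$,
\begin{equation}\label{EI}
\sigma P(\chi(t))+\cD(t)+\int_0^t\Big(\frac12\int\nu_\chi|\ub|^2+\cS\Big)\le\sigma P(\chi_0)+\int_0^t\!\!\int\fb_\chi\cdot\ub .
\end{equation}
\end{definition}

\begin{remark}
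As usual in De Giorgi's formulation, half of the dissipation is measured by the transport velocity $\ub$ and half by the velocity $\wb$ that the forces generate. If $\cD(t)=0$, then (2) is the distributional form of \eqref{M1} and \eqref{M4}. In that case $\wb=\ub(t)$, since $\int\nu_\chi(\ub-\wb)\cdot\vb=0$ for all $\vb$ in the dense subspace $\BV$ of $\BH$.
\end{remark}

\begin{remark}
Suppose that $(\chi,\ub)$ satisfies (1), (2) and (4) with $\cD=0$ and $\cS=\frac12\int\nu_\chi|\ub|^2$, and that $\Hd(\Omega\cap\overline S\setminus S)=0$ for a.e.\ $t$. De Rham's theorem gives $p$ with $\nabla p=-\gb$ in $\Omega\setminus\overline S$. By \cite[Proposition 4.4]{AFP}, $\Phi(p-\phi)$ is an $SBV$ function that jumps only on $\overline S$. Hence (3) holds with $\wb=\ub$ and $Q=0$. In particular, by Lemma \ref{BEL}, classical solutions are weak solutions.
\end{remark}

Our results are the following.

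\begin{theorem}[Existence of finite energy weak solutions]\label{thmEx}
Let $d=2,3$, $\nu_\pm>0$ and $\fb_\pm\in\R^d$. For every $\chi_0\in BV(\Omega;\{0,1\})$ and every $T>0$, the Muskat problem has a finite energy weak solution.

More precisely, assume (A1)--(A2) and let $(\vp_\eps,\mu_\eps,\ub_\eps)$, $\eps\to0$, be any sequence of finite energy weak solutions of the CHD system whose data satisfy \eqref{wp}. Then, along a subsequence, $\vp_\eps\to2\chi-1$ in $C([0,T];L^2(\Omega))$ and $\ub_\eps\rightharpoonup\ub$ in $L^2(0,T;\BH)$, where $(\chi,\ub)$ is such a solution.
\end{theorem}

\begin{theorem}[Weak-strong uniqueness]\label{thmuni}
Let $d=2,3$. Let $(\tchi,\tilde\ub)$ be a classical solution on $[0,T]$, and let $(\chi,\ub)$ be a finite energy weak solution with $\chi_0=\tchi(0)$. Then
\[
\chi=\tchi,\qquad\ub=\tilde\ub,\qquad\cD=0 .
\]
For other $\chi_0$, the relative energy $\cR$ defined in \eqref{RE} satisfies $\cR(t)\le C\,\cR(0)^{\exp(-Ct)}$ for a.e.\ $t$, provided $\cR(0)\le1$. The constant depends only on $K$, $T$, $\Omega$, the coefficients and the classical solution.
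\end{theorem}

\begin{corollary}[Sharp interface limit]\label{corlim}
Assume (A1)--(A2) and let $(\tchi,\tilde\ub)$ be a classical solution on $[0,T]$. Every family of finite energy weak solutions of the CHD system whose data satisfy \eqref{wp} with $\chi_0=\tchi(0)$ obeys
\[
\vp_\eps\to2\tchi-1\ \text{ in }C([0,T];L^2(\Omega)),\qquad\ub_\eps\to\tilde\ub\ \text{ strongly in }L^2(0,T;\BH),
\]
and $E_\eps(\vp_\eps(t))\to\sigma\Hd(\Gamma(t))$ for every $t\in[0,T]$.
\end{corollary}

\begin{remark}
Condition (A2) covers $m_\eps=m_0\eps^\alpha$ for all $0<\alpha\le1$. We do not treat smaller mobilities, rates of convergence, or classical interfaces that meet $\partial\Omega$. We also do not claim that $\cD$ vanishes after the first singularity.
\end{remark}

\section{Existence of Weak Solutions}

We first solve the CHD system at fixed $\eps$. We then study the limit $\eps\to0$ at a fixed time, and finally restore the time variable.

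\subsection{A time discretization scheme}

The next result is the construction of \cite[Section 3]{HWW} with the conduit removed and a bounded force added; see also \cite{DGL}. We give the argument, which is short in this setting.

\begin{proposition}\label{CHDex}
Assume (A1) and fix $\eps,m_\eps>0$. For every $\vp_0\in H^1(\Omega)$, the CHD system has a finite energy weak solution with $\vp(0)=\vp_0$.
\end{proposition}

\begin{proof}
Given a step $\tau>0$ and $\vp^k\in H^1(\Omega)$, we look for $\vp=\vp^{k+1}$, $\mu$ and $\ub\in\BH$ such that
\begin{gather*}
\frac{\vp-\vp^k}{\tau}+\dv(\vp\ub)=m_\eps\Delta\mu,\qquad\mu=-\eps\Delta\vp+\frac{\vp^3-\vp^k}{\eps},\\
\nu(\vp^k)\ub=-\nabla p+\mu\nabla\vp+\fb(\vp^k),
\end{gather*}
with Neumann conditions for $\vp$ and $\mu$.

Take $\hat\mu\in L^4(\Omega)$ of mean zero. By strictly convex minimization, there is a unique $\vp$ with the mean of $\vp^k$ that solves the second equation with $\mu=\hat\mu+\mathrm{const}$. By monotonicity and elliptic regularity, $\hat\mu\mapsto\vp$ is bounded and continuous into $H^2$. The third equation, with $\hat\mu$ in place of $\mu$, determines $\ub\in\BH$ by the Lax-Milgram lemma. The first equation then determines a function $\mathcal N(\hat\mu)\in H^1$ of mean zero in place of $\mu$. The map $\mathcal N$ is continuous and compact in $L^4$.

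Suppose that $\hat\mu=s\mathcal N(\hat\mu)$ with $0<s\le1$. We test the three equations with $\hat\mu$, $\vp-\vp^k$ and $\ub$, and use $(\vp^3-\vp^k)(\vp-\vp^k)\ge F(\vp)-F(\vp^k)$. The two coupling terms cancel, and
\begin{equation}\label{DEL}
E_\eps(\vp)+\tau\int\nu(\vp^k)|\ub|^2+\frac{\tau m_\eps}{s}\|\nabla\hat\mu\|^2\le E_\eps(\vp^k)+\tau\int\fb(\vp^k)\cdot\ub .
\end{equation}
This bounds $\hat\mu$ independently of $s$. The Leray-Schauder theorem gives a fixed point, and hence a solution of the scheme.

By \eqref{DEL} with $s=1$, the piecewise constant interpolants of $\vp$, $\nabla\mu$ and $\ub$ are bounded in $L^\infty H^1$, $L^2L^2$ and $L^2L^2$, respectively. The second equation bounds the mean of $\mu$ and yields $\|\vp\|_{H^3}\le C(1+\|\mu\|_{H^1})$. The difference quotients of $\vp$ are bounded in $L^2(0,T;(W^{1,4})')$. By Simon's compactness theorem \cite{Si}, a subsequence of the interpolants of $\vp$ converges strongly in $L^2H^2$. Their translates by $\tau$ converge in $L^2L^2$ to the same limit. We can therefore pass to the limit in the equations, and the energies converge at a.e.\ time. Summation of \eqref{DEL} and lower semicontinuity give \eqref{EIeps} for a.e.\ $t$, and then for all $t$ by weak continuity.
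\end{proof}

\subsection{The limit at a fixed time}

\begin{proposition}\label{static}
Assume (A1)--(A2). Let $(\vp_\eps,\mu_\eps,\ub_\eps,p_\eps)\in H^3\times H^1\times\BH\times H^1$ satisfy \eqref{C2}--\eqref{C3} and the Neumann condition for $\vp_\eps$. Suppose that, along a sequence $\eps\to0$,
\[
\vp_\eps\to2\chi-1\text{ in }L^2,\quad\ub_\eps\rightharpoonup\wb\text{ in }\BH,\quad m_\eps\|\nabla\mu_\eps\|^2\to Q,\quad E_\eps(\vp_\eps)\to E\le E_* .
\]
Then $\cD:=E-\sigma P(\chi)\ge0$, and $\wb$ satisfies the force balance and the pressure law with a constant $K=K(E_*,m_0)$.
\end{proposition}

\begin{proof}
We pass to subsequences without comment. Put $a=\sqrt{2F}$ and $\gb_\eps=\nu(\vp_\eps)\ub_\eps-\fb(\vp_\eps)$. Then $\gb_\eps\rightharpoonup\gb=\nu_\chi\wb-\fb_\chi$ in $L^2$. By (A2), $\|\nabla\mu_\eps\|=O(\eps^{-1/2})$. Since $\int\mu_\eps=\eps^{-1}\int F'(\vp_\eps)$ and $|F'|\le C(\sqrt F+F)$, we get
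\begin{equation}\label{mu}
\|\mu_\eps\|_{H^1}=O(\eps^{-1/2}).
\end{equation}
Let $\omega$, $\Xi$ and $M$ be the weak-$*$ limits, as measures on $\overline\Omega$, of
\[
e_\eps,\qquad\Xi_\eps=\tfrac\eps2|\nabla\vp_\eps|^2-\eps^{-1}F(\vp_\eps),\qquad M_\eps=\eps\nabla\vp_\eps\otimes\nabla\vp_\eps .
\]
Equations \eqref{C2}--\eqref{C3} give
\begin{equation}\label{stress}
\gb_\eps+\nabla p_\eps=\nabla e_\eps-\dv M_\eps,\qquad\int\gb_\eps\cdot\vb=\int M_\eps:\nabla\vb\quad\forall\,\vb\in\BV .
\end{equation}

\textbf{Step 1. Equipartition up to the defect.}
Let $c:\R\to\R$ be continuous and bounded, and let $\omega_c$ be the limit of $c(\vp_\eps)e_\eps$. If $c\ge0$, then $c(\vp_\eps)e_\eps\ge(ca)(\vp_\eps)|\nabla\vp_\eps|$. Lower semicontinuity of the total variation gives $\omega_c\ge(\int_{-1}^1ca)|D\chi|$. In particular $\omega'=\omega-\sigma|D\chi|$ is a nonnegative measure of mass $\cD$. Applying the same bound to $\|c\|_\infty\pm c$, we find for general $c$
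\begin{equation}\label{wMM}
\Big|\omega_c-\Big(\int_{-1}^1ca\Big)|D\chi|\Big|\le\|c\|_\infty\,\omega' .
\end{equation}

Let $k\in C^1_c(-1,1)$. The set $\{k(\vp_\eps)\ne0\}$ has measure $O(\eps)$. By \eqref{mu} and $H^1\subset L^6$, we have $\|\mu_\eps k(\vp_\eps)\|_{L^1}=O(\eps^{1/3})$. Testing \eqref{C2} with $k(\vp_\eps)$ times a function in $C^1(\overline\Omega)$, we obtain
\begin{equation}\label{kid}
\eps k'(\vp_\eps)|\nabla\vp_\eps|^2+\eps^{-1}(F'k)(\vp_\eps)=c_1(\vp_\eps)\Xi_\eps+c_2(\vp_\eps)e_\eps\overset{*}{\rightharpoonup}0,
\end{equation}
where $c_1=a(k/a)'$ and $c_2=(ak)'/a$ are extended by zero. Note that $\int_{-1}^1c_2a=0$.

For $0<\eta\le\frac14$ we choose $k(s)=a(s)\beta_\eta(s)\int_0^sa^{-1}$. Here $\beta_\eta$ is a cut-off that equals $1$ for $|s|\le1-2\eta$, vanishes for $|s|\ge1-\eta$, and satisfies $|\beta_\eta'|\le2/\eta$. Then
\[
|c_1|+|c_2|\le C\log(1/\eta),\qquad c_1=1\ \text{ on }[-1+2\eta,1-2\eta].
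\]
By \eqref{kid} and $|\Xi_\eps|\le e_\eps$, we have $|\Xi|\le\omega_{|1-c_1|}+|\omega_{c_2}|$. Hence \eqref{wMM} gives
\[
|\Xi|(\overline\Omega)\le C\log(1/\eta)\big(\eta^2P(\chi)+\cD\big)
\]
with an absolute constant $C$. We take $\eta^2=\min\{\cD,\frac1{16}\}$, or let $\eta\to0$ if $\cD=0$. This yields
\begin{equation}\label{disc}
|\Xi|(\overline\Omega)\le C(E_*)\,\ell(\cD).
\end{equation}

\textbf{Step 2. The force balance.}
Write $\mathbf a=\sqrt\eps\,\nabla\vp_\eps$ and $b=a(\vp_\eps)/\sqrt\eps$. The functions $\int_{-1}^{\vp_\eps}a$ converge to $\sigma\chi$ in $L^1$, because $\vp_\eps$ is bounded in $L^4$. Thus $b\,\mathbf a\overset{*}{\rightharpoonup}\sigma D\chi$ in $\Omega$. Also $b^2=e_\eps-\Xi_\eps\overset{*}{\rightharpoonup}\sigma|D\chi|+\omega'-\Xi$. For $\xi\in C_c(\Omega;\R^d)$ with $|\xi|\le1$, we have
\begin{gather*}
M_\eps=(\mathbf a-b\xi)\otimes(\mathbf a-b\xi)+b\,\mathbf a\otimes\xi+\xi\otimes b\,\mathbf a-b^2\xi\otimes\xi,\\
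\int|\mathbf a-b\xi|^2\le2\int(e_\eps-\xi\cdot b\,\mathbf a)\longrightarrow2\cD+2\sigma\int_S(1-\xi\cdot\nb).
\end{gather*}
We let $\eps\to0$, and then $\xi\to\nb$ in $L^1(|D\chi|)$. The result is
\[
\big|M-\sigma\,\nb\otimes\nb\,|D\chi|\big|(\overline\Omega)\le3\cD+|\Xi|(\overline\Omega).
\]
Together with \eqref{stress} and \eqref{disc}, this proves \eqref{FB}.

\textbf{Step 3. The pressure law.}
The function $\vp_\eps$ is $C^1$. Define
\[
q_\eps=p_\eps-\mu_\eps(\vp_\eps-\sgn\vp_\eps).
\]
On the open set $\{\vp_\eps\neq0\}$, equation \eqref{C3} becomes
\[
\nabla q_\eps=-\gb_\eps-(\vp_\eps-\sgn\vp_\eps)\nabla\mu_\eps .
\]
Moreover $|\vp_\eps-\sgn\vp_\eps|^2\le4F(\vp_\eps)\le4\eps e_\eps$.

We claim that, after adding constants to $p_\eps$, the functions $q_\eps$ are bounded in weak $L^1$ on compact subsets of $\Omega$. By \eqref{mu}, $q_\eps-p_\eps$ is bounded in $L^1$. Extend $e_\eps$, $M_\eps$ and $\gb_\eps$ by zero, and use the Newtonian potential to define
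\[
p'_\eps=\Delta^{-1}\dv(\nabla e_\eps-\dv M_\eps-\gb_\eps).
\]
These functions are bounded in distributions, and in weak $L^1(\Omega)$ by the Calder\'on-Zygmund theorem. By \eqref{stress}, $p_\eps-p'_\eps$ is harmonic in $\Omega$ and its gradient is bounded in distributions. The mean value property then bounds this gradient locally uniformly. As $\Omega$ is connected, the claim follows.

Fix a smooth $\beta:\R\to[0,1]$ with $\beta(s)=0$ for $|s|\le\frac14$ and $\beta(s)=1$ for $|s|\ge\frac12$. Put $\beta_\eps=\beta(\vp_\eps)$. Then $\beta_\eps\to1$ a.e.\ and $|\nabla\beta_\eps|\le Ce_\eps$. Let $\phi\in C^1(\overline\Omega)$, and let $\Phi\in C^1(\R)$ be bounded with bounded derivative. The chain rule gives
\begin{equation}\label{chain}
\begin{split}
\big|\nabla\big(\beta_\eps\Phi(q_\eps-\phi)\big)+\beta_\eps\Phi'(q_\eps-\phi)&(\gb_\eps+\nabla\phi)\big|\\
&\le C\|\Phi\|_\infty e_\eps+2\|\Phi'\|_\infty\sqrt{\eps e_\eps}\,|\nabla\mu_\eps| .
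\end{split}
\end{equation}
With $\Phi=\arctan$ and $\phi=0$, this shows that $\beta_\eps\arctan q_\eps$ is bounded in $W^{1,1}$. So $q_\eps$ converges a.e.\ to a function $p$, which is finite a.e.\ by the claim.

Now let $\Phi\in\mathcal A$. Subtracting a constant, we may assume that $\|\Phi\|_\infty\le\osc\Phi$. The vector field on the left of \eqref{chain} converges in distributions to $D\Phi(p-\phi)+\Phi'(p-\phi)(\gb+\nabla\phi)$. For compact $G'\subset G$, we have $\limsup\int_{G'}e_\eps\le\omega(G)\le A_G$. Also $\limsup\eps\|\nabla\mu_\eps\|^2\le Q/m_0$. Hence \eqref{PL} follows from \eqref{chain} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thmEx}}

Well-prepared data exist and Proposition \ref{CHDex} supplies solutions. It therefore suffices to prove the second assertion.

By \eqref{EIeps} and (A1), $E_\eps(\vp_\eps(t))\le E_*$ for all $t$, and $\ub_\eps$ and $\sqrt{m_\eps}\,\nabla\mu_\eps$ are bounded in $L^2(\Omega\times(0,T))$. Thus $\vp_\eps$ is bounded in $L^\infty L^4$ and equicontinuous with values in $(W^{1,4})'$. For any times $t_\eps$, the sequence $\vp_\eps(t_\eps)$ is precompact in $L^2$. The Arzel\`a-Ascoli theorem gives a subsequence with
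\[
\vp_\eps\to2\chi-1\ \text{ in }C([0,T];L^2),\qquad\ub_\eps\rightharpoonup\ub\ \text{ in }L^2(0,T;\BH).
\]
Since $m_\eps\nabla\mu_\eps\to0$ in $L^2$, we obtain \eqref{TR}.

The work $\int_0^t\!\int\fb(\vp_\eps)\cdot\ub_\eps$ converges to $\int_0^t\!\int\fb_\chi\cdot\ub$ for every $t$. By \eqref{EIeps}, the energy minus the work is nonincreasing outside a null set of times. Helly's theorem gives a further subsequence with $E_\eps(\vp_\eps(t))\to E(t)$ for a.e.\ $t$. Define
\[
\cD=E-\sigma P(\chi),\qquad\cS_\eps=\frac12\int\nu(\vp_\eps)|\ub_\eps|^2+m_\eps\|\nabla\mu_\eps\|^2,\qquad\cS=\liminf_{\eps\to0}\cS_\eps .
\]
In \eqref{EIeps} with $s=0$, we apply Fatou's lemma to $\cS_\eps$ and weak lower semicontinuity to the other half of the viscous term. This gives $\cS\in L^1(0,T)$ and \eqref{EI}.

For a.e.\ $t$, choose a subsequence, depending on $t$, along which $\cS_\eps(t)\to\cS(t)$, $\ub_\eps(t)\rightharpoonup\wb$ and $m_\eps\|\nabla\mu_\eps(t)\|^2\to Q$. Then \eqref{slope} holds. Proposition \ref{static} gives $\cD(t)\ge0$ and the rest of (3).

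It remains to check (2). Fix $\vb\in\BV$. The functions $b_\eps(t)=\int(\nu(\vp_\eps)\ub_\eps-\fb(\vp_\eps))\cdot\vb$ are uniformly bounded by \eqref{stress}. They converge weakly to $b(t)=\int(\nu_\chi\ub-\fb_\chi)\cdot\vb$. Let $J(t)$ be the closed interval in which \eqref{FB} requires $b(t)$ to lie. For each $L>0$, Proposition \ref{static} shows that
\[
\operatorname{dist}(b_\eps(t),J(t))\,\mathbf 1_{\{\cS_\eps(t)\le L\}}\to0\qquad\text{for a.e.\ }t .
\]
Since $|\{\cS_\eps>L\}|\le C/L$, the distance tends to zero in $L^1(0,T)$. By convexity, $b(t)\in J(t)$ for a.e.\ $t$. Letting $\vb$ run through a countable dense subset of $\BV$ completes the proof. \qed

\section{Weak-strong Uniqueness}

Fix a classical solution and a weak solution on $[0,T]$. Below, $C$ and the constants in $O(\cdot)$ depend only on the quantities named in Theorem \ref{thmuni}.

\subsection{The relative energy inequality}

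Choose $\delta\in(0,1)$ such that, for all $t$, the set $N=\{|z|<\delta\}$ is compactly contained in $\Omega$ and $(y,s)\mapsto y+s\nabla z(y)$ is a diffeomorphism of $\Gamma\times[-\delta,\delta]$ onto $\overline N$. Let $\pi:N\to\Gamma$ be the projection. Fix an even $\zeta\in C_c^\infty(-\delta,\delta)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac\delta2,\frac\delta2]$. Set
\[
\xi=(1-z^2)\zeta(z)\nabla z,\qquad\vartheta=\int_0^z\zeta(s)\,ds,\qquad H=-\sigma\dv\xi .
\]
Following \cite{FH}, we define
\begin{equation}\label{RE}
\begin{split}
\cR&=\cD+\sigma\int_S(1-\xi\cdot\nb)+\int|\chi-\tchi||\vartheta|\\
&=\sigma P(\chi)+\cD-\int\chi(H+\vartheta)+\int\tchi\vartheta,
\end{split}
\end{equation}
with the convention $\cD(0)=0$. Since $2(1-\xi\cdot\nb)=|\nb-\xi|^2+1-|\xi|^2$ and $1-|\xi|^2\ge\vartheta^2$, we have
\begin{equation}\label{coer}
\int_S\big(|\nb-\xi|^2+\vartheta^2\big)+\int_{S\cap N}|\nb-\nabla z|^2\le C\cR .
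\end{equation}
The weight $|\vartheta|$ is comparable to $\min\{|z|,\delta\}$. Thus every Lipschitz function that vanishes on $\Gamma$ is $O(|\vartheta|)$.

Extend $p^\pm$ smoothly to $\overline\Omega\times[0,T]$, and define $\ub^\pm=(\fb_\pm-\nabla p^\pm)/\nu_\pm$ everywhere. Put
\[
\BU=\chi\ub^++(1-\chi)\ub^-,\qquad\Theta=H+\vartheta-p^++p^- .
\]
By \eqref{M4}, $\Theta=0$ on $\Gamma$.

The function $\dv\ub^-$ vanishes in $\Omega^-$. By \eqref{M3}, it has mean zero on each component of $\Omega^+$. Bogovskii's operator inverts the divergence from mean zero functions in $W^{k,r}_0$ into $W_0^{k+1,r}$ \cite[Section III.3]{Ga}. Correcting $\ub^-$ in $\Omega^+$ with it, we obtain for each $t$ a field
\[
\BB\in\BV,\qquad\BB=\ub^-\ \text{ in }\Omega^-,\qquad\|\BB\|_{C^2}\le C .
\]
No time regularity of $\BB$ will be needed. The field $\BW=\ub^+-\BB$ is divergence free in $\Omega^+$ and tangent to $\Gamma$. Its trace on $\Gamma$ is the jump of the classical velocity.

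\begin{lemma}\label{REI}
There is $\mathcal I\in L^1(0,T)$ with $\cR(t)\le\cR(0)+\int_0^t\mathcal I$ for a.e.\ $t$. At a.e.\ time, with $\wb$ and $Q$ as in Definition \ref{defweak},
\begin{equation}\label{Ibound}
\mathcal I\le-\frac12\int\nu_\chi\big(|\ub-\BU|^2+|\wb-\BU|^2\big)-Q-I_1-I_2+C\ell(\cR),
\end{equation}
where
\[
I_1=\int\nu_\chi(\wb-\BU)\cdot(\BU-\BB),\qquad I_2=\int(\chi-\tchi)(\ub-\BB)\cdot\nabla\Theta .
\]
\end{lemma}

\begin{proof}
We subtract \eqref{TR} with $\phi=H+\vartheta$ from \eqref{EI}. Since $\vartheta=0$ on $\Gamma$, we have $\frac d{dt}\int\tchi\vartheta=\int\tchi\partial_t\vartheta$. This gives the first assertion with
\begin{equation}\label{Idef}
\mathcal I=-\frac12\int\nu_\chi|\ub|^2-\cS+\int\big(\fb_\chi-\chi\nabla(H+\vartheta)\big)\cdot\ub-\int\chi\partial_tH+\int(\tchi-\chi)\partial_t\vartheta .
\end{equation}

By \eqref{M3}, $r=\partial_tz+\BB\cdot\nabla z$ vanishes on $\Gamma$. Hence $\partial_t\vartheta+\BB\cdot\nabla\vartheta=O(|\vartheta|)$. Moreover $\int\tchi\,\BB\cdot\nabla\vartheta=0$, because $\tchi\vartheta$ is Lipschitz. Therefore
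\begin{equation}\label{bulk}
\int(\tchi-\chi)\partial_t\vartheta=\int\chi\,\BB\cdot\nabla\vartheta+O(\cR).
\end{equation}

Next, write $\xi=\alpha(z)\nabla z$, so that $\alpha(0)=1$ and $\alpha'(0)=0$. Set
\[
\rb=\partial_t\xi+(\BB\cdot\nabla)\xi+(\nabla\BB)^T\xi-(\xi\cdot\nabla\BB\,\xi)\xi=\nabla(\alpha r)-(\xi\cdot\nabla\BB\,\xi)\xi .
\]
The first expression gives $\xi\cdot\rb=\alpha\alpha'r+(1-|\xi|^2)\,\xi\cdot\nabla\BB\,\xi=O(\vartheta^2)$. The second shows that $\rb$ is normal on $\Gamma$. So $\rb=0$ on $\Gamma$, and $\rb=O(|\vartheta|)$. Writing $\nb=(\nb-\xi)+\xi$ and using \eqref{coer}, we find $\int_S|\nb\cdot\rb|\le C\cR$.

The field $(\BB\cdot\nabla)\xi-\nabla\BB\,\xi-\BB\dv\xi$ is divergence free and compactly supported, so its flux through $S$ vanishes. Consequently,
\begin{align*}
-\int\chi\partial_tH&=-\sigma\int_S\nb\cdot\partial_t\xi\\
&=\sigma\int_S\big(\nb\cdot\nabla\BB\,\xi+\xi\cdot\nabla\BB\,\nb-\xi\cdot\nabla\BB\,\xi\big)-\int_SH\,\BB\cdot\nb+O(\cR).
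\end{align*}
The bracket equals $\nb\cdot\nabla\BB\,\nb-(\nb-\xi)\cdot\nabla\BB\,(\nb-\xi)$. By \eqref{coer} and the force balance for $\wb$,
\begin{equation}\label{surf}
-\int\chi\partial_tH=\int(\nu_\chi\wb-\fb_\chi)\cdot\BB+\int\chi\,\BB\cdot\nabla H+O(\ell(\cR)).
\end{equation}

We insert \eqref{bulk}, \eqref{surf} and \eqref{slope} into \eqref{Idef}. Note that
\[
\fb_\chi-\chi\nabla(H+\vartheta)=\nu_\chi\BU-(\chi-\tchi)\nabla\Theta+\nabla(p^--\tchi\Theta),
\]
and that $\ub-\BB$ is orthogonal to gradients. It follows that
\[
\mathcal I\le\int\nu_\chi\Big(-\tfrac12|\ub|^2-\tfrac12|\wb|^2+\BU\cdot(\ub-\BB)+\wb\cdot\BB\Big)-Q-I_2+C\ell(\cR).
\]
Completing the two squares gives \eqref{Ibound}.
\end{proof}

The field $\BU-\BB$ is not small, and $\|\chi-\tchi\|$ is only $O(\cR^{1/4})$. Thus neither $I_1$ nor $I_2$ can be handled by the Cauchy-Schwarz inequality alone. The next two lemmas supply the cancellations.

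\subsection{Lipschitz approximation of the interface}

\begin{lemma}\label{Lip}
Let $\kappa\in(0,\delta/2)$. For a.e.\ $t$ there is $h:\Gamma\to\R$ with $\|h\|_{W^{1,\infty}}\le\kappa$ such that the open set $G=(\Omega^+\setminus N)\cup\{x\in N:z>h\circ\pi\}$ satisfies
\begin{equation}\label{Lipest}
\|h\|_{H^1(\Gamma)}^2+\int|\chi-\mathbf 1_G|+\Hd(S\cap G)\le C_\kappa\cR .
\end{equation}
\end{lemma}

\begin{proof}
We write $|Y|=\Hd(Y)$ for $Y\subset\Gamma$. Let $S_g$ be the part of $S$ where $|z|<\delta/2$ and $\nb\cdot\nabla z>\frac12$, and let $S_b=S\setminus S_g$. By \eqref{coer}, $\Hd(S_b)\le C\cR$. Let $n_g(y)$ and $n_b(y)$ count the points of $S_g$ and $S_b$ on the segment $\pi^{-1}(y)$. The Jacobian of $\pi|_S$ is comparable to $|\nb\cdot\nabla z|$, so the area formula gives $\int_\Gamma n_b\le C\cR$.

We apply the slicing theorem \cite[Theorem 3.108]{AFP} in the coordinates $(y,z)$. For a.e.\ $y$, the restriction of $\chi$ to $\pi^{-1}(y)$ has bounded variation. It jumps exactly at the points of $S$, and the sign of each jump is that of $\nb\cdot\nabla z$. Upward and downward jumps alternate, whence $n_g\le1+n_b$. The area formula now yields, for Borel sets $Y\subset\Gamma$,
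\begin{equation}\label{over}
\Hd(S\cap\pi^{-1}Y)\le\Hd(S_b)+C\int_Yn_g\le C(|Y|+\cR).
\end{equation}

Let $\Gamma_1$ be the set of such $y$ with $n_g=1$ and $n_b=0$. If $n_g=n_b=0$, then $\chi$ is constant on the segment and differs from $\tchi$ on half of it. The volume term in \eqref{RE} bounds the measure of these $y$ by $C\cR$. Hence $|\Gamma\setminus\Gamma_1|\le C\cR$.

Define
\[
h_0(y)=\int_{-\delta}^\delta(\tchi-\chi)\big(y+s\nabla z(y)\big)\zeta(s)\,ds .
\]
For $y\in\Gamma_1$, the only point of $S$ on $\pi^{-1}(y)$ has height $h_0(y)$, and $\chi=\mathbf 1_{\{z>h_0(y)\}}$ on that segment. The inequality $|Z|^2\le4\int_Z|s|\,ds$ for $Z\subset\R$ gives $\|h_0\|_{L^2(\Gamma)}^2\le C\cR$. Derivatives in $y$ are taken in directions orthogonal to $\nabla z$. Therefore $h_0\in BV(\Gamma)$, and
\[
|Dh_0|(Y)\le C\int_{S\cap\pi^{-1}Y}|\nb-\nabla z| .
\]
Over $\Gamma_1$, the map $\pi|_S$ is injective with Jacobian bounded below. By \eqref{coer}, the restriction of $|Dh_0|$ to $\Gamma_1$ therefore has a density $\varrho$ with $\|\varrho\|_{L^2}^2\le C\cR$. By \eqref{over}, $|Dh_0|(\Gamma\setminus\Gamma_1)\le C\cR$.

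Let $\mathcal M$ be the maximal function of $|Dh_0|$ on $\Gamma$. For small $c>0$, let $\Gamma_2$ be the set of Lebesgue points of $h_0$ in $\Gamma_1$ at which $|h_0|+\mathcal M\le c\kappa$. We use the $L^2$ maximal inequality for $\varrho$ and the weak $L^1$ maximal inequality for the rest of $|Dh_0|$. They give $|\Gamma\setminus\Gamma_2|\le C_\kappa\cR$. At Lebesgue points one has (cf.\ \cite[Theorem 5.34]{AFP})
\[
|h_0(y)-h_0(y')|\le C\operatorname{dist}_\Gamma(y,y')\big(\mathcal M(y)+\mathcal M(y')\big).
\]
So, if $c$ is small, $h_0|_{\Gamma_2}$ extends to a function $h$ on $\Gamma$ with $\|h\|_{W^{1,\infty}}\le\kappa$.

Almost everywhere on $\Gamma_2$, $\nabla h$ equals the approximate gradient of $h_0$, and hence $|\nabla h|\le\varrho$. This bounds the first term in \eqref{Lipest}. Over $\Gamma_2$ we have $\chi=\mathbf 1_G$, and $S$ does not meet $G$. Over $\Gamma\setminus\Gamma_2$ we use the bound on $|\Gamma\setminus\Gamma_2|$ and \eqref{over}. Outside $N$ we use \eqref{RE} and \eqref{coer}. This bounds the other two terms.
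\end{proof}

\subsection{An estimate for pressures with a small jump set}

A gradient is orthogonal to divergence free fields. The following lemma measures the failure of this fact for a pressure that may jump, by any amount, on a set of area $A$.

\begin{lemma}\label{press}
Let $G\subset\R^d$ be a bounded connected Lipschitz domain. Let $C_G$ be such that $\|v\|_{L^{d/(d-1)}(G)}\le C_G|Dv|(G)$ whenever $v\in BV(G)$ vanishes on at least half of $G$. Suppose that $q:G\to\R$ is measurable, $\gamma\in L^2(G;\R^d)$, and $A,\Lambda\ge0$ satisfy
\[
|D\Phi(q)+\Phi'(q)\gamma|(G)\le A\osc\Phi+\Lambda\|\Phi'\|_\infty,\qquad\forall\,\Phi\in\mathcal A .
\]
If $\vb\in L^\infty(\R^d;\R^d)$ is divergence free in $\R^d$ and vanishes outside $G$, then
\[
\Big|\int_G\gamma\cdot\vb\Big|\le C(C_G,|G|)\,\|\vb\|_\infty\big(\sqrt A\,\|\gamma\|_{L^2(G)}+\Lambda\big).
\]
\end{lemma}

\begin{proof}
We may assume that $A>0$, as the case $A=0$ follows in the limit. We may also assume that $A\le|G|/2$ and $C_GA^{1/d}\le\frac12$, since otherwise the Cauchy-Schwarz inequality suffices. After adding a constant, $0$ is a median of $q$.

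For $i\ge1$, put
\[
V_i=2^{-i}|G|,\qquad k_i=\inf\{k\ge0:\ |\{q>k\}|\le V_i\},
\]
so that $k_1=0$. Let $j$ be the largest index with $V_j\ge A$. Suppose that $i<j$ and $\Delta_i=k_{i+1}-k_i>0$. Then $|\{q>k_i\}|\le V_i$ and $|\{q\ge k_{i+1}\}|\ge V_{i+1}$. Take $\Phi\in\mathcal A$ equal to $0$ below $k_i$ and to $\Delta_i$ above $k_{i+1}$, with $0\le\Phi'\le2$. We obtain
\[
\Delta_iV_{i+1}^{1-1/d}\le C_G\big(2V_i^{1/2}\|\gamma\|_{L^2(G)}+A\Delta_i+2\Lambda\big).
\]
Since $A\le V_{i+1}$, we have $C_GA\le\frac12V_{i+1}^{1-1/d}$, and the middle term can be absorbed. Using $A\le V_{i+1}$ once more, we get
\[
A\Delta_i\le CV_{i+1}^{1/d}\big(\sqrt A\,\|\gamma\|_{L^2(G)}+\Lambda\big).
\]
We sum this geometric series over $i<j$ and argue in the same way for $-q$. This produces $k\ge0$ with
\begin{equation}\label{level}
|\{|q|>k\}|\le4A,\qquad Ak\le C\big(\sqrt A\,\|\gamma\|_{L^2(G)}+\Lambda\big).
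\end{equation}

For $\eta>0$, choose $\Phi\in\mathcal A$ with $\Phi'=1$ on $[-k,k]$, $0\le\Phi'\le1$ and $\osc\Phi\le2k+\eta$. Smooth $\Phi(q)$ by a partition of unity and mollification, as in \cite[Theorem 3.9]{AFP}. This procedure reproduces $L^1$ fields in the limit and does not increase the mass of measures. It thus gives $v_n\in W^{1,1}(G)$ with
\[
\limsup_{n\to\infty}\|\nabla v_n+\Phi'(q)\gamma\|_{L^1(G)}\le A(2k+\eta)+\Lambda .
\]
Each $v_n$ extends to $W^{1,1}(\R^d)$, so $\int_G\nabla v_n\cdot\vb=0$. Therefore
\[
\Big|\int_G\gamma\cdot\vb\Big|\le\|\vb\|_\infty\Big(\int_{\{|q|>k\}}|\gamma|+A(2k+\eta)+\Lambda\Big).
\]
We let $\eta\to0$ and conclude by \eqref{level}.
\end{proof}

\subsection{Proof of Theorem \ref{thmuni}}

We work at a time at which Lemmas \ref{REI} and \ref{Lip} apply.

\textbf{Step 1. Moving the velocity jump.}
With $h$ and $G$ from Lemma \ref{Lip}, define
\[
X(x)=x+\zeta(z)\,h(\pi x)\nabla z\quad\text{in }N,\qquad X(x)=x\quad\text{elsewhere}.
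\]
We fix $\kappa$, independently of $t$, so small that $X-\mathrm{id}$ has Lipschitz constant at most $\frac12$. Then $X$ is a bi-Lipschitz map of $\R^d$. It preserves each segment $\pi^{-1}(y)$, and $X(\Omega^+)=G$. Let $\lambda=(|h|+|\nabla h|)\circ\pi$ in $N$ and $\lambda=0$ elsewhere. Then
\begin{equation}\label{Xest}
|X-\mathrm{id}|+|\nabla X-I|\le C\lambda,\qquad\lambda\circ X=\lambda,\qquad\|\lambda\|^2\le C\cR .
\end{equation}

Define $\BW'$ by the Piola transform
\[
\BW'\circ X=\frac{\nabla X\,(\tchi\BW)}{\det\nabla X}.
\]
This field is uniformly bounded and vanishes outside $G$. It is divergence free in $\R^d$, since $\int\BW'\cdot\nabla\phi=\int_{\Omega^+}\BW\cdot\nabla(\phi\circ X)=0$ for smooth $\phi$. In particular $\BW'\in\BH$. By \eqref{Xest},
\begin{equation}\label{Wpt}
|\BW'-\BW|\le C\lambda\qquad\text{in }G .
\end{equation}
We can write
\[
\BU-\BB-\BW'=(\chi-\mathbf 1_G)\BW+\mathbf 1_G(\BW-\BW')+(1-\chi)(\ub^--\BB).
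\]
As $|\ub^--\BB|\le C\tchi|\vartheta|$, it follows from \eqref{Lipest}, \eqref{Wpt} and \eqref{RE} that
\begin{equation}\label{WL2}
\|\BU-\BB-\BW'\|^2\le C\cR .
\end{equation}

\textbf{Step 2. Estimate of $I_1$.}
Let $p$ be the pressure associated with $\wb$. Set $q=p-p^+$ and
\[
\gamma=\nu_\chi\wb-\fb_\chi+\nabla p^+=\nu_\chi(\wb-\BU)+(1-\chi)\nabla(p^+-p^-).
\]
By \eqref{Lipest}, $\int_G(1-\chi)\le C\cR$. Together with \eqref{WL2}, this gives
\begin{gather*}
\|\gamma\|_{L^2(G)}\le C\|\wb-\BU\|+C\sqrt\cR,\\
\Big|I_1-\int_G\gamma\cdot\BW'\Big|\le C\sqrt\cR\,\|\wb-\BU\|+C\cR .
\end{gather*}
Also $A_G\le C\cR$ by \eqref{Lipest}. Hence the pressure law \eqref{PL}, with $\phi=p^+$, is the hypothesis of Lemma \ref{press} with $A=C\cR$ and $\Lambda=C\sqrt{\cR Q}$.

The set $G$ has a fixed finite number of components, and their closures are disjoint. They are uniformly bi-Lipschitz images of the components of $\Omega^+(0)$, so the constants $C_G$ are uniformly bounded. We apply Lemma \ref{press} on each component, with $\vb$ the restriction of $\BW'$, and obtain
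\begin{equation}\label{I1}
|I_1|\le C\sqrt\cR\,\big(\|\wb-\BU\|+\sqrt Q\big)+C\cR .
\end{equation}

\textbf{Step 3. Estimate of $I_2$.}
Put $\vb=\ub-\BB-\BW'\in\BH$. By \eqref{WL2}, $\|\vb\|\le\|\ub-\BU\|+C\sqrt\cR$. We split
\[
I_2=\int(\chi-\mathbf 1_G)(\ub-\BB)\cdot\nabla\Theta+\int(\mathbf 1_G-\tchi)\,\vb\cdot\nabla\Theta+\int_{G\setminus\Omega^+}\BW'\cdot\nabla\Theta=:J_1+J_2+J_3 .
\]
Since $\BU-\BB$ is bounded, \eqref{Lipest} gives $|J_1|\le C\sqrt\cR\,\|\ub-\BU\|+C\cR$.

The functions $\tchi\Theta$ and $(\tchi\Theta)\circ X^{-1}$ are Lipschitz, so their gradients are orthogonal to $\vb$. Hence, by \eqref{Xest},
\[
|J_2|=\Big|\int_G\vb\cdot\nabla(\Theta-\Theta\circ X^{-1})\Big|\le C\|\vb\|\,\|\lambda\|\le C\sqrt\cR\,\|\ub-\BU\|+C\cR .
\]

On $\Gamma$, $\BW$ is tangential and $\nabla\Theta$ is normal, so $\BW\cdot\nabla\Theta=O(|\vartheta|)$. With \eqref{Wpt}, this gives $|\BW'\cdot\nabla\Theta|\le C\lambda$ on $G\setminus\Omega^+=\{h\circ\pi<z\le0\}$. Thus
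\[
|J_3|\le C\int_\Gamma|h|\big(|h|+|\nabla h|\big)\le C\cR .
\]
Altogether,
\begin{equation}\label{I2}
|I_2|\le C\sqrt\cR\,\|\ub-\BU\|+C\cR .
\end{equation}

\textbf{Step 4. Conclusion.}
We insert \eqref{I1} and \eqref{I2} into \eqref{Ibound} and use Young's inequality. This gives $\mathcal I\le-\frac14\int\nu_\chi|\ub-\BU|^2+C\ell(\cR)$ at a.e.\ time. The bound no longer involves $\wb$, $Q$ or $h$, so their measurability in time is irrelevant. Integrating, we have for a.e.\ $t$
\begin{equation}\label{final}
\cR(t)+\frac14\int_0^t\!\!\int\nu_\chi|\ub-\BU|^2\le\cR(0)+C\int_0^t\ell(\cR).
\end{equation}

Let $\cR(0)<y_0\le2$ and $y(t)=y_0+C\int_0^t\ell(\cR)$. Then $\cR\le y$ and $y'\le C\ell(y)$. Since $\ell(y)\le C(1+y)$, the function $y$ is bounded on $[0,T]$ by a constant $L$ independent of $y_0$. Hence $y'\le Cy\log(eL/y)$, which integrates to
\[
y(t)\le eL\,\big(y_0/(eL)\big)^{\exp(-Ct)} .
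\]
Letting $y_0\downarrow\cR(0)$ gives the stability estimate.

If $\chi_0=\tchi(0)$, then $\cR(0)=0$, and so $\cR=0$ a.e. Thus $\cD=0$ and $\chi=\tchi$. Then $\BU=\tilde\ub$, and \eqref{final} gives $\ub=\tilde\ub$. \qed

\subsection{Proof of Corollary \ref{corlim}}

By Theorems \ref{thmEx} and \ref{thmuni}, every sequence $\eps\to0$ has a subsequence along which $\vp_\eps\to2\tchi-1$ in $C([0,T];L^2)$ and $\ub_\eps\rightharpoonup\tilde\ub$. Hence the whole family converges in this sense. For every $t$, \eqref{EIeps}, \eqref{wp} and \eqref{law} give
\[
\limsup_{\eps\to0}\Big(E_\eps(\vp_\eps(t))+\int_0^t\!\!\int\nu(\vp_\eps)|\ub_\eps|^2\Big)\le\sigma P(\tchi(t))+\int_0^t\!\!\int\nu_{\tchi}|\tilde\ub|^2 .
\]
Each term on the left has lower limit at least the corresponding term on the right. Therefore each term converges. For $t=T$, this shows that $\sqrt{\nu(\vp_\eps)}\,\ub_\eps$ converges strongly in $L^2(\Omega\times(0,T))$. By (A1), so does $\ub_\eps$. \qed

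\end{document}
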